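\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\IRS}{IRS}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\supp}{supp}
\def\cK{\mathcal K}
\def\F{\mathbb F}
\def\Z{\mathbb Z}
\def\one{\mathbf 1}
\def\sm{\setminus}

\begin{document}
\title{Finitely generated amenable groups without invariant random subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct an infinite, finitely generated, amenable group $G$ whose only ergodic invariant random subgroups are the trivial subgroup and $G$ itself. Every character of $G$ is a convex combination of the trivial and the regular character. The augmentation ideal is the only nontrivial closed ideal of $C^*(G)$, so this algebra is just-infinite. It is also the only nontrivial ideal of the group algebra of $G$ over any field. Every finitely generated residually finite amenable group embeds in such a group.
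\end{abstract}

\tableofcontents

\section{Introduction}

A countable group acts by conjugation on the space of its subgroups. The invariant probability measures of this action are called {\em invariant random subgroups} (IRS's) and have been studied from many sides; see for instance \cite{SZ94, Ve12, AGV14, Bo15, BGK15, AB17}. A basic aim is to find out how large, or how small, the collection of IRS's can be within a given class of groups. We show that the smallest conceivable answer occurs among finitely generated amenable groups.

We first fix notation. For a countable group $G$, the set $\Sub(G)$ of its subgroups is closed in $\{0,1\}^G$, and $\IRS(G)$ is the simplex of conjugation-invariant Borel probability measures on it. The {\em perfect kernel} $\cK(G)$ is the largest perfect subset of $\Sub(G)$, and $\IRS_*(G)$ consists of the IRS's supported on $\cK(G)$. Every non-atomic IRS belongs to $\IRS_*(G)$. Bowen, Grigorchuk and Kravchenko \cite{BGK15} posed the problem of describing the part of $\IRS(G)$ generated by the non-atomic ergodic measures. For the lamplighter groups they proved that $\IRS_*(G)$ is the Poulsen simplex, the largest of all metrizable simplices.

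At the other extreme are the {\em strongly simple} groups, whose only ergodic IRS's are the point masses $\delta_{\{e\}}$ and $\delta_G$. Examples include the simple Higman--Thompson groups \cite{DM14}, the groups $\mathrm{PSL}_n$ over countably infinite fields \cite{PT16}, and many inductive limits of finite alternating groups \cite{TT18}. Each of these is either non-amenable or not finitely generated. Center-free higher rank lattices come close, since their other ergodic IRS's arise from subgroups of finite index \cite{SZ94, DG25, MY26}, but they too are non-amenable.

Amenability works against strong simplicity, because every nonempty closed invariant subset of $\Sub(G)$ then carries an IRS. The infinite finitely generated simple amenable groups of \cite{JM13, Ne18, KS23} act on Cantor sets, with nontrivial elements fixing open sets, and the stabilizer of a random point is a nontrivial IRS. As far as we know, it has been open whether an infinite finitely generated amenable group can be strongly simple. Our first result is:

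\begin{theorem}\label{thm:main1}
Every finitely generated residually finite amenable group embeds in an infinite, finitely generated, amenable, simple group $G$ with the following properties.
\begin{enumerate}
\item The only ergodic measures in $\IRS(G)$ are $\delta_{\{e\}}$ and $\delta_G$.
\item Every proper subgroup of $G$ has a sequence of conjugates converging to $\{e\}$.
\item $\cK(G)$ is a Cantor set, and $\IRS_*(G)$ is the single point $\delta_{\{e\}}$.
\end{enumerate}
\end{theorem}

Thus every ergodic probability measure preserving action of $G$, other than the action on a point, is essentially free. There are continuum many such groups up to isomorphism. Indeed, there are continuum many finitely generated residually finite amenable groups \cite{Gr84}, and a countable group has only countably many finitely generated subgroups.

Theorem \ref{thm:main1} follows from a stronger statement. A {\em character} of $G$ is a conjugation-invariant positive definite function with value $1$ at $e$. The trivial character is $\one_G$ and the regular character is $\one_{\{e\}}$.

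\begin{theorem}\label{thm:main2}
For the same group $G$, every character is a convex combination of $\one_G$ and $\one_{\{e\}}$. Every unitary representation of $G$ which is not a multiple of the trivial one weakly contains the regular representation.
\end{theorem}

To explain the last result, recall that an infinite-dimensional $C^*$-algebra is {\em just-infinite} if all its proper quotients are finite-dimensional. Grigorchuk, Musat and R{\o}rdam \cite{GMR18} asked whether a full group $C^*$-algebra can have this property, and Belyaev, Grigorchuk and Shumyatsky \cite{BGS17} gave locally finite examples. We know of no earlier finitely generated example. On the algebraic side, the first group algebras whose only nontrivial ideal is the augmentation ideal were found in \cite{BHPS76}; the groups there are not finitely generated either.

\begin{theorem}\label{thm:main3}
For the same group $G$, the augmentation ideal is the only nonzero proper closed two-sided ideal of $C^*(G)$. In particular $C^*(G)$ is just-infinite. For every field $\F$, the augmentation ideal is the only nonzero proper two-sided ideal of $\F[G]$.
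\end{theorem}

The idea is to iterate the passage from a set to its lamp configurations. Let $X_{k+1}$ be the set of nonzero configurations on the finite set $X_k$. The groups $\Alt(X_k)$ form a chain with locally finite union $L$. To obtain a finitely generated group containing $L$, we adjoin infinite products of commuting permutations, one from each level. The resulting action on $\bigcup_k X_k$ looks very different from two points of view. Seen from a uniformly random point of $X_k$, the action of $L$ is almost free, and this rules out characters. Seen from a fixed base point, infinitely many of the sets $X_k$ are attached to the rest of the Schreier graph by a bounded number of edges, and this gives amenability.

Several ingredients are borrowed. The rigidity of non-diagonal limits of alternating groups, such as $L$, is known from work of Zalesskii \cite{Za91}, Thomas and Tucker-Drob \cite{TT18} and Thomas \cite{Th20}. Our infinite products are modelled on the directed generators of the groups in \cite{Gr84}, and more closely on the telescopes of Kionke and Schesler \cite{KS23}. Those authors use telescopes to embed finitely generated residually finite amenable groups in finitely generated simple amenable groups. The proof of amenability follows the method of \cite{JM13, JNS16, JMMS18}. What is new is the use of exponentially growing levels in such a construction, which keeps amenability and destroys all non-free actions.

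\subsection{Plan of the paper}

\S\ref{sec:prelim} introduces configurations and gates and states the three results we quote. The group $G$ is defined in \S\ref{sec:group} and shown to be amenable in \S\ref{sec:amenable}. Theorems \ref{thm:main2} and \ref{thm:main1} are proved in \S\ref{sec:measures}, and Theorem \ref{thm:main3} in \S\ref{sec:ideals}.

\section{Preliminaries}\label{sec:prelim}

Let $A=\{0,1,\dots,12\}$. A {\em configuration} on a finite set $X$ is a function $f:X\to A$ which is not identically zero. Let $E(X)$ be the set of configurations. We identify $x\in X$ with the configuration equal to $1$ at $x$ and to $0$ elsewhere, so that $X\subset E(X)$.

The group $\Sym(X)$ acts on $E(X)$ by $(\sigma f)(\sigma x)=f(x)$. This extends its action on $X$, and we regard $\Sym(X)$ as a subgroup of $\Sym(E(X))$. If $|X|\ge5$ then $\Alt(X)$ is perfect, so it lies in $\Alt(E(X))$.

\begin{definition}
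Let $I\subset X$ and $\beta\in\Sym(E(I))$. Extend $\beta$ to $A^I$ by fixing $0$. The {\em gate on $I$} given by $\beta$ is the permutation of $E(X)$ which replaces $f|_I$ by $\beta(f|_I)$ and does not change $f$ outside $I$.
\end{definition}

The following facts are used without comment. Gates on disjoint sets commute. A gate on $I$ fixes every configuration vanishing on $I$. An element $\sigma\in\Sym(X)$ conjugates gates on $I$ to gates on $\sigma I$, and commutes with them if it fixes $I$ pointwise.

For $I\subset X$ with $|I|\ge4$, let $Q_I$ be the group of gates on $I$ given by $\Alt(E(I))$. The next lemma is a variant of standard universality results for reversible gates; compare \cite{BKS17}.

\begin{lemma}\label{lem:gen}
If $|X|\ge4$ then the groups $Q_I$ with $|I|=4$ generate $\Alt(E(X))$.
\end{lemma}
\begin{proof}
Let $Q$ be the group they generate. It lies in $\Alt(E(X))$ because each $Q_I$ is perfect. We induct on $|X|$, the case $|X|=4$ being trivial. Let $|X|\ge5$. By induction $Q$ contains $Q_{X\sm\{i\}}$ for every $i\in X$.

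First, $Q$ is $2$-transitive. Given distinct $f,f'\in E(X)$, there is $i\in X$ such that their restrictions to $X\sm\{i\}$ are distinct and nonzero, since at most three points have to be avoided. Using $Q_{X\sm\{i\}}$ we can arrange that $f=1$ and $f'=2$ on $X\sm\{i\}$. Then, using $Q_{X\sm\{j\}}$ for some $j\ne i$, we can arrange that $f=1$ and $f'=2$ everywhere.

Next, $Q$ contains a $3$-cycle. Write $X=\{i,j\}\sqcup R$ and choose distinct $z_0,\dots,z_4\in A^R$. The group $Q_{X\sm\{i\}}$ has an element whose set of moved points is
$$\{f:~f(j)=1,\ f|_R\in\{z_0,z_1,z_2\}\},$$
and $Q_{X\sm\{j\}}$ has an element whose set of moved points is
$$\{f:~f(i)=1,\ f|_R\in\{z_0,z_3,z_4\}\}.$$
These two sets meet in exactly one point, so the commutator of the two elements is a $3$-cycle. A $2$-transitive group containing a $3$-cycle contains the alternating group.
\end{proof}

Apart from standard facts, we rely on three published theorems. If $G$ acts on a set $\Omega$ and $D$ is a group, $D^{(\Omega)}$ denotes the group of finitely supported functions $\Omega\to D$, with the action $(g\cdot c)(y)=c(g^{-1}y)$.

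\begin{theorem}[{\cite[Corollary 1.4 and Theorem 4.2]{JMMS18}}]\label{thm:JMMS}
Let a finitely generated group $G$ act transitively on $\Omega$ with recurrent Schreier graph, and let $D$ be an amenable group. A subgroup of $D^{(\Omega)}\rtimes G$ is amenable if its intersection with $\{e\}\times G$ is amenable.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{LS08}}]\label{thm:LS}
For every $\theta<1$ there is $\eta>0$ such that the following holds for all large $n$. If $\sigma\in\Sym(n)$ has at most $n^\theta$ fixed points, then $|\chi(\sigma)|\le\chi(e)^{1-\eta}$ for every irreducible character $\chi$ of $\Sym(n)$.
\end{theorem}

Irreducible characters of finite groups are not normalized, so $\chi(e)$ is the degree.

\begin{theorem}[\cite{KS24}]\label{thm:KS}
Every finitely generated residually finite amenable group embeds in a finitely generated residually finite amenable group which is perfect.
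\end{theorem}

\section{The group $G$}\label{sec:group}

Fix a finitely generated residually finite amenable group $H$. By Theorem \ref{thm:KS} we may assume that $H$ is perfect. A reader who wants only one example may take $H$ to be trivial. Put
$$B=\Alt(E(\{1,2,3,4\})),\qquad D=B\times H.$$
The group $D$ is finitely generated, amenable and perfect.

\subsection{A tower of configuration spaces}

Let $X_0=\{o\}$ and $X_{k+1}=E(X_k)$. Then $X_0\subset X_1\subset X_2\subset\cdots$, and we put $\Omega=\bigcup_kX_k$. For $k\ge1$ let $L_k=\Alt(X_k)$. These groups form an increasing chain. Their union $L$ is an infinite locally finite group acting faithfully and transitively on $\Omega$. For $I\subset X_k$, let $E_k(I)\subset X_{k+1}$ be the set of configurations on $X_k$ that vanish outside $I$.

We choose sets $S_k\subset X_k$ and partitions $S_k=C_k\sqcup W_k\sqcup V_k$, for $k\ge1$, such that
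$$S_1=X_1,\qquad o\in C_k,\qquad |W_k|=4,\qquad S_{k+1}=E_k(C_k).$$
Note that $o\in S_{k+1}$ and $|S_{k+1}|=13^{|C_k|}-1\ge12$. Call the level $k$ {\em narrow} if $C_k=\{o\}$. In that case $|S_{k+1}|=12$.

The choice is made as follows. Let $N_1\ge N_2\ge\cdots$ be finite index normal subgroups of $H$ with trivial intersection. As long as we take $V_k=\emptyset$, the numbers $|S_k|$ strictly increase. We do so until $|S_k|\ge5+[H:N_1]$. We make this level narrow, so that $|V_k|\ge[H:N_1]$, and we let $H$ act on $V_k$ as on $H/N_1$ together with some fixed points. Starting from the next level we repeat the procedure with $N_2$, and so on. Thus there are infinitely many narrow levels, and every nontrivial element of $H$ acts nontrivially on some $V_k$.

Identify each $W_k$ with $\{1,2,3,4\}$. For $d=(b,h)\in D$, let $\varphi_k(d)$ be the product of the gate on $W_k$ given by $b$ and the gate on $V_k$ which permutes the sites of $V_k$ by $h$. So $\varphi_k(d)$ is a gate on
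$$P_k:=W_k\sqcup V_k=S_k\sm C_k .$$
Since $D$ is perfect, $\varphi_k$ is a homomorphism from $D$ to $L_{k+1}$.

For each $y\in\Omega$ choose $\ell_y\in L$ with $\ell_yo=y$, taking $\ell_o=e$. Put
$$S_{k,y}=\ell_yS_k,\qquad \varphi_{k,y}(d)=\ell_y\varphi_k(d)\ell_y^{-1}.$$
We always have $y\in\ell_yC_k\subset S_{k,y}$. If $\ell_y\in L_k$, then $\varphi_{k,y}(d)$ is a gate on $\ell_yP_k\subset X_k$, and $S_{k+1,y}=E_k(\ell_yC_k)$.

\begin{lemma}\label{lem:spine}
Let $y\in\Omega$. In (a)--(c) assume that $\ell_y\in L_k$.
\begin{enumerate}
\item[(a)] If $\ell\in L_k$ fixes $S_{k,y}$ pointwise, then for all $j\ge k$ it fixes $S_{j,y}$ pointwise and commutes with $\varphi_{j,y}(D)$.
\item[(b)] If $a\in L_{k+1}$ is a gate on a subset of $X_k\sm\ell_yC_k$, then for all $j>k$ it fixes $S_{j,y}$ pointwise and commutes with $\varphi_{j,y}(D)$.
\item[(c)] Every point of $X_k\sm S_{k,y}$ is fixed by $\varphi_{j,y}(D)$ for all $j\ge k$.
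\item[(d)] If $\ell\in L$ fixes $y$, then it fixes $S_{k,y}$ pointwise for all large $k$. If $z\ne y$, then $S_{k,y}\cap S_{k,z}=\emptyset$ for all large $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Such an $\ell$ commutes with all gates on $S_{k,y}$ and fixes all configurations that vanish outside $S_{k,y}$. In particular it fixes $S_{k+1,y}$ pointwise. Now induct.

(b) The gate $a$ fixes $S_{k+1,y}=E_k(\ell_yC_k)$ pointwise. Apply (a) at level $k+1$.

(c) A point $u\in X_k\sm S_{k,y}$, viewed as a configuration, vanishes on $S_{k,y}$. So it is fixed by $\varphi_{k,y}(D)$ and lies in $X_{k+1}\sm S_{k+1,y}$. Now induct.

(d) Choose a narrow level $m$ with $\ell,\ell_y,\ell_z\in L_m$. Then $S_{m+1,y}=E_m(\{y\})$ and $S_{m+1,z}=E_m(\{z\})$, which gives both claims for $k=m+1$. The first persists by (a). The second persists because $E_k(I)$ and $E_k(I')$ are disjoint when $I$ and $I'$ are.
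\end{proof}

\subsection{Directed elements}

By Lemma \ref{lem:spine}(b), the groups $\varphi_k(D)$ commute with each other and fix $o$. By (d) and (c), every other point of $\Omega$ is moved by only finitely many of them. So the product
$$T_k(d)=\varphi_k(d)\,\varphi_{k+1}(d)\,\varphi_{k+2}(d)\cdots$$
converges pointwise on $\Omega$ and defines a homomorphism $T_k:D\to\Sym(\Omega)$.

\begin{definition}
Let $G<\Sym(\Omega)$ be the group generated by $L_1$ and $T_1(D)$.
\end{definition}

The group $G$ is finitely generated because $D$ is.

\begin{proposition}\label{prop:basic}
The group $G$ contains $L$ and a copy of $H$. The normal closure of $L$ in $G$ is $G$.
\end{proposition}
\begin{proof}
We show by induction that $G$ contains $L_k$ and $T_k(D)$. Suppose this holds for $k$. Let $b_0\in B$ be induced by a $3$-cycle of $\{1,2,3,4\}$. Then $\varphi_k(b_0)$ is a $3$-cycle of $W_k$, so it belongs to $L_k$. Hence
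$$T_{k+1}(b_0)=\varphi_k(b_0)^{-1}T_k(b_0)\in G.$$
Conjugating by $T_k(b)$ gives $T_{k+1}(bb_0b^{-1})\in G$ for all $b\in B$. Since $B$ is simple, $G$ contains $T_{k+1}(B)$, and therefore $\varphi_k(B)=Q_{W_k}$. The $L_k$-conjugates of $Q_{W_k}$ are all the groups $Q_I$ with $I\subset X_k$ and $|I|=4$. So $L_{k+1}<G$ by Lemma \ref{lem:gen}. It follows that $T_{k+1}(d)=\varphi_k(d)^{-1}T_k(d)\in G$ for all $d\in D$.

For $j<k$ the group $\varphi_j(D)$ fixes $V_k\subset S_k$ pointwise by Lemma \ref{lem:spine}(b). For $j>k$ it does so by (c), since $V_k\subset X_{k+1}\sm S_{k+1}$. So for $h\in H$ the element $T_1(h)$ acts on $V_k$ as $h$ does, and $T_1$ is injective on $H$.

Finally, take $y\ne o$. Choose $m$ such that $\ell_y\in L_m$ and $S_k\cap S_{k,y}=\emptyset$ for all $k\ge m$. For $i,j\ge m$ the groups $\varphi_i(D)$ and $\varphi_{j,y}(D)$ commute. If $i=j$ they consist of gates on disjoint sets, and otherwise Lemma \ref{lem:spine}(b) applies. So $T_m(D)$ commutes with $\ell_yT_m(D)\ell_y^{-1}$. Modulo the normal closure of $L$, both groups have the same image as $T_1(D)$, and this image is the whole quotient. The quotient is therefore both abelian and perfect, hence trivial.
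\end{proof}

\subsection{Truncations}

We now show that, at high levels, an element of $G$ differs from an element of $L$ by gates placed over finitely many points of $\Omega$. For $d\in D$, let $c_d\in D^{(\Omega)}$ be equal to $d$ at $o$ and trivial elsewhere. Let $\hat G<D^{(\Omega)}\rtimes G$ be generated by the elements
\begin{equation}\label{eq:gens}
(e,\ell),\quad \ell\in L_1,\qquad\text{and}\qquad (c_d,T_1(d)),\quad d\in D.
\end{equation}
This generating set is symmetric because $T_1(D)$ fixes $o$. The group $\hat G$ projects onto $G$.

For $c\in D^{(\Omega)}$ and large $k$ put
$$\Pi_k(c)=\prod_{y\in\supp c}\varphi_{k,y}(c(y))\in L_{k+1}.$$
By Lemma \ref{lem:spine}(d), the factors are gates on disjoint sets once $k$ is large. For the same reason, given $c$ and $c'$, we have $\Pi_k(cc')=\Pi_k(c)\Pi_k(c')$ for all large $k$.

\begin{proposition}\label{prop:trunc}
For every $(c,g)\in\hat G$ there are elements $g_k\in L_k$ which converge to $g$ pointwise on $\Omega$ and satisfy:
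\begin{enumerate}
\item[(i)] for each $y\in\Omega$, the element $\ell_{gy}^{-1}g_k\ell_y$ fixes $S_k$ pointwise for all large $k$;
\item[(ii)] $g_{k+1}=\Pi_k(c)\,g_k$ for all large $k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Suppose that $(c,g)$ and $(c',h)$ have such sequences. We claim that $g_kh_k$ works for their product $(c\,(g\cdot c'),gh)$. Pointwise convergence is clear, and (i) follows from
$$\ell_{ghy}^{-1}g_kh_k\ell_y=(\ell_{ghy}^{-1}g_k\ell_{hy})(\ell_{hy}^{-1}h_k\ell_y).$$
Fix $y\in\Omega$. For large $k$, the element $\ell_{gy}^{-1}g_k\ell_y$ of $L_k$ commutes with $\varphi_k(D)$ by (i). In other words, $g_k\varphi_{k,y}(d)g_k^{-1}=\varphi_{k,gy}(d)$ for all $d\in D$. So for large $k$,
$$g_{k+1}h_{k+1}=\Pi_k(c)\,g_k\,\Pi_k(c')\,h_k=\Pi_k(c)\,\Pi_k(g\cdot c')\,g_kh_k,$$
which is (ii).

It remains to treat the generators \eqref{eq:gens}. For $(e,\ell)$ take $g_k=\ell$. Then (i) follows from Lemma \ref{lem:spine}(d), because $\ell_{\ell y}^{-1}\ell\ell_y$ fixes $o$.

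For $(c_d,g)$ with $g=T_1(d)$, take $g_k=\varphi_1(d)\cdots\varphi_{k-1}(d)$. Convergence and (ii) are immediate. For $y=o$, (i) follows from Lemma \ref{lem:spine}(b). For $y\ne o$, choose $m$ such that $\ell_y\in L_m$ and $S_j\cap S_{j,y}=\emptyset$ for all $j\ge m$. By (b), $\varphi_j(d)$ fixes $S_{k,y}$ pointwise whenever $m\le j<k$. So $g_k$ agrees with $g_m$ on $S_{k,y}$ for all $k\ge m$, and in particular $gy=g_my$. Thus $\ell_{gy}^{-1}g_k\ell_y$ agrees on $S_k$ with $\ell_{gy}^{-1}g_m\ell_y$. The latter is an element of $L$ which is independent of $k$ and fixes $o$. By (d) it fixes $S_k$ pointwise for large $k$.
\end{proof}

The next lemma transfers rigidity from $L$ to $G$. Let $p\in\{2,3\}$, and let $\alpha$ be a permutation of $A$ of order $p$ whose only fixed point is $0$. It consists of six transpositions or four $3$-cycles, so it is even. For $u\in X_k$, let $a_{k,u}\in L_{k+1}$ be the gate on $\{u\}$ which applies $\alpha$ to the value at $u$.

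\begin{lemma}\label{lem:key}
Let $g\in G\sm\{e\}$. There are infinitely many $u\in\Omega$ such that $gu\ne u$ and
$$g\,a_{k,u}\,g^{-1}=a_{k,gu}\qquad\text{for all large }k.$$
\end{lemma}
\begin{proof}
Choose $(c,g)\in\hat G$, let $F=\supp c$, and let $g_k$ be as in Proposition \ref{prop:trunc}.

We first show that $g$ moves infinitely many points. Take $y$ with $gy\ne y$ and any $y'\ne y$. For large $k$, let $f_k\in X_{k+1}$ be the configuration on $X_k$ with value $1$ at $y$, value $2$ at $y'$ and $0$ elsewhere. Define $f_k'$ in the same way from $gy$ and $gy'$. For large $k$ we have $g_kf_k=f_k'\neq f_k$.

Let $z\in F$. Each of the points $gy,gy'$ either equals $z$, and then lies in $\ell_zC_k$, or lies outside $S_{k,z}$ for large $k$ by Lemma \ref{lem:spine}(d). At least one of them differs from $z$. So for large $k$ the configuration $f_k'$ vanishes on $\ell_zP_k$ and does not belong to $S_{k+1,z}$. By Lemma \ref{lem:spine}(c), it is then fixed by $\varphi_{j,z}(D)$ for all $j\ge k$. Now Proposition \ref{prop:trunc}(ii) gives $g_jf_k=f_k'$ for all $j\ge k$, so $gf_k=f_k'\ne f_k$. The points $f_k\in X_{k+1}\sm X_k$ are pairwise distinct.

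It now suffices to prove the displayed identity for every $u$ with $gu\notin F$. For large $k$ we have $g_ku=gu$, and $gu\notin S_{k,z}$ for all $z\in F$. The first condition gives $g_ka_{k,u}=a_{k,gu}g_k$. The second, together with Lemma \ref{lem:spine}(b), shows that $a_{k,gu}$ commutes with $\Pi_j(c)$ for all $j\ge k$. Hence $g_ja_{k,u}=a_{k,gu}g_j$ for all $j\ge k$. Let $j\to\infty$.
\end{proof}

\section{Amenability}\label{sec:amenable}

\begin{theorem}\label{thm:amenable}
The group $G$ is amenable.
\end{theorem}
\begin{proof}
Let $\Sigma\subset L_1\cup T_1(D)$ be a finite symmetric generating set of $G$. The Schreier graph of $\Omega$ with respect to $\Sigma$ is connected because $L<G$.

The element $T_1(d)$ is the product of an element of $L_k$ and $T_k(d)$. The first factor preserves $X_k$, and the second fixes $X_k\sm S_k$ pointwise by Lemma \ref{lem:spine}(c). So at most $|\Sigma|\,|S_k|$ edges leave $X_k$. For infinitely many $k$ we have $|S_k|=12$. The finite sets $X_k$ exhaust $\Omega$, so we obtain infinitely many pairwise disjoint sets of edges, of bounded size, each separating $o$ from infinity. By the Nash-Williams criterion \cite[\S2.5]{LP16}, the graph is recurrent.

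If $(e,g)\in\hat G$, then the sequence $g_k$ of Proposition \ref{prop:trunc} is eventually constant, so $g\in L$. Thus $\hat G\cap(\{e\}\times G)$ is locally finite. By Theorem \ref{thm:JMMS} the group $\hat G$ is amenable, and so is its quotient $G$.
\end{proof}

\section{Characters and conjugation-invariant measures}\label{sec:measures}

For $g\in L_k$, let $\varepsilon_k(g)$ be the maximum of $|\chi(g)|/\chi(e)$ over the nontrivial irreducible characters $\chi$ of $L_k$.

\begin{lemma}\label{lem:decay}
If $g\in L\sm\{e\}$ then $\varepsilon_k(g)\to0$ as $k\to\infty$.
\end{lemma}
\begin{proof}
Let $g\in L_{k-2}$, and put $N=|X_{k-1}|$ and $n=|X_k|=13^N-1$. The element $g$ sends some $x\in X_{k-2}$ to a different point $x'$, and every configuration on $X_{k-2}$ fixed by $g$ takes equal values at $x$ and $x'$. So $g$ fixes at most $N/13$ points of $X_{k-1}$, and hence has at most $7N/13$ cycles there. A configuration on $X_{k-1}$ is fixed by $g$ exactly when it is constant on these cycles. So the number of fixed points of $g$ in $X_k$ is at most
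$$13^{7N/13}-1\le n^{7/13}.$$

Let $\chi$ be a nontrivial irreducible character of $L_k$. There is an irreducible character $\tilde\chi$ of $\Sym(X_k)$, of degree at least $n-1$, whose restriction is either $\chi$ or $\chi+\chi'$, where $\chi'$ is the conjugate of $\chi$ by an odd permutation. The element $g$ fixes the constant configurations, so it commutes with a transposition, and $\chi'(g)=\chi(g)$. In both cases $\chi(g)/\chi(e)=\tilde\chi(g)/\tilde\chi(e)$. By Theorem \ref{thm:LS}, $\varepsilon_k(g)\le(n-1)^{-\eta}$ for large $k$, with $\eta>0$ independent of $k$.
\end{proof}

In a unitary representation of $G$, let $p_k$ denote the orthogonal projection onto the $L_k$-fixed vectors. These projections decrease strongly to the projection onto the $L$-fixed vectors.

\begin{proposition}\label{prop:average}
Let $\pi$ be a unitary representation of $G$, and let $\xi$ be orthogonal to all $L$-fixed vectors. Then the functions
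$$\psi_k(g)=\frac1{|L_k|}\sum_{\ell\in L_k}\langle\pi(\ell^{-1}g\ell)\xi,\xi\rangle$$
converge pointwise on $G$ to $\|\xi\|^2\one_{\{e\}}$.
\end{proposition}
\begin{proof}
We may assume $\|\xi\|=1$. By Schur's lemma, the restriction of $\psi_k$ to $L_k$ is a convex combination of the functions $\chi/\chi(e)$ with $\chi$ irreducible, and the trivial character has weight $\|p_k\xi\|^2$. So for $g\in L\sm\{e\}$ and large $k$,
$$|\psi_k(g)|\le\|p_k\xi\|^2+\varepsilon_k(g),$$
and the right hand side tends to $0$.

Let $\psi$ be any pointwise limit of a subsequence of $(\psi_k)$. It is positive definite, invariant under conjugation by $L$, and zero on $L\sm\{e\}$. We must show that $\psi(g)=0$ for every $g\in G\sm\{e\}$. We use an orthogonality argument of Bekka \cite{Be07}.

Take $u$ as in Lemma \ref{lem:key}. For large $k$ put
$$h_k=a_{k,u}\,g\,a_{k,u}^{-1}=a_{k,u}a_{k,gu}^{-1}\,g .$$
The element $a_{k,u}a_{k,gu}^{-1}\in L_{k+1}$ sends $u\in X_k$ to the configuration with value $\alpha(1)\ne1$ at $u$. This point is not in $X_k$, so the element is not in $L_k$. Hence $h_jh_k^{-1}\in L\sm\{e\}$ for $j\ne k$.

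Write $\psi=\langle\rho(\cdot)v,v\rangle$ with $\rho$ a unitary representation and $v$ a unit vector. The vectors $\rho(h_k)^{-1}v$ are orthonormal, and $\langle v,\rho(h_k)^{-1}v\rangle=\psi(h_k)=\psi(g)$ for all large $k$. Bessel's inequality gives $\psi(g)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\phi=\langle\pi(\cdot)\xi,\xi\rangle$ be a character. Write $\xi=\xi'+\xi''$, where $\xi''$ is $L$-fixed and $\xi'$ is orthogonal to the $L$-fixed vectors. Average the identity $\phi(g)=\phi(\ell^{-1}g\ell)$ over $\ell\in L_k$. The two cross terms are $\langle\pi(g)p_k\xi',\xi''\rangle$ and $\langle\pi(g)\xi'',p_k\xi'\rangle$, and both tend to $0$. So Proposition \ref{prop:average} gives
$$\phi(g)=\langle\pi(g)\xi'',\xi''\rangle+\|\xi'\|^2\one_{\{e\}}(g).$$
It follows that the function $\langle\pi(\cdot)\xi'',\xi''\rangle$ is conjugation-invariant. The stabilizer of $\xi''$ is the set on which this function equals $\|\xi''\|^2$, so it is a normal subgroup. It contains $L$, and hence equals $G$ by Proposition \ref{prop:basic}. Therefore $\phi=\|\xi''\|^2\one_G+\|\xi'\|^2\one_{\{e\}}$.

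Now let $\pi$ be a unitary representation which is not a multiple of the trivial one. By Proposition \ref{prop:basic}, $L$ acts nontrivially, so there is a unit vector orthogonal to the $L$-fixed vectors. By Proposition \ref{prop:average}, $\one_{\{e\}}$ is a pointwise limit of convex combinations of diagonal matrix coefficients of $\pi$. So $\pi$ weakly contains the regular representation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main1}]
The group $G$ is finitely generated, infinite and amenable, and contains $H$, by Proposition \ref{prop:basic} and Theorem \ref{thm:amenable}. It is simple by Theorem \ref{thm:main2}, since the indicator function of a normal subgroup is a character. In particular, every proper subgroup has infinite index.

(1) Let $\mu\in\IRS(G)$. The function $\phi(g)=\mu\{\Lambda:~g\in\Lambda\}$ is a character, so it takes a constant value $t$ on $G\sm\{e\}$. Let $(F_n)$ be a left F{\o}lner sequence. All left cosets of a subgroup $\Lambda$ have asymptotically the same density in $F_n$. Hence $|F_n\cap\Lambda|/|F_n|\to0$ whenever $\Lambda\ne G$. By dominated convergence,
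$$t=\lim_{n\to\infty}\frac1{|F_n|}\sum_{g\in F_n}\phi(g)=\mu(\{G\}).$$
So $\mu\{\Lambda\ne G:~g\in\Lambda\}=0$ for each $g\ne e$. Therefore $\mu=t\delta_G+(1-t)\delta_{\{e\}}$.

(2) Since $G$ is finitely generated, $G$ is an isolated point of $\Sub(G)$. So the closure of the conjugacy class of a proper subgroup does not contain $G$. By amenability this closure carries an IRS, which must be $\delta_{\{e\}}$ by (1).

(3) The groups $\varphi_k(B)$ are nonabelian, simple and commute with each other. They generate their direct sum, which has uncountably many subgroups. So $\cK(G)$ is nonempty, and is thus a Cantor set. It is closed and invariant and does not contain the isolated point $G$. By amenability and (1), it carries exactly one IRS, namely $\delta_{\{e\}}$.
\end{proof}

\section{Ideals in the group algebras of $G$}\label{sec:ideals}

The algebraic half of Theorem \ref{thm:main3} uses a familiar computation with idempotents. Suppose $M<G$ is a finite abelian subgroup whose order is invertible in $\F$. For a homomorphism $\chi:M\to\F^*$ put
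$$e_\chi=|M|^{-1}\sum_{a\in M}\chi(a)^{-1}a .$$

\begin{lemma}\label{lem:idem}
Let $J$ be a two-sided ideal of $\F[G]$, and let $x\in J$ have $e\in\supp x$. Suppose that for every $g\in\supp x\sm\{e\}$ there is $a\in M$ with $gag^{-1}\in M$ and $\chi(gag^{-1})\ne\chi(a)$. Then $e_\chi\in J$.
\end{lemma}
\begin{proof}
For such $g$ and $a$ we have
$$\chi(a)\,e_\chi ge_\chi=e_\chi ga\,e_\chi=e_\chi(gag^{-1})g\,e_\chi=\chi(gag^{-1})\,e_\chi ge_\chi,$$
so $e_\chi ge_\chi=0$. Hence $e_\chi xe_\chi$ is a nonzero multiple of $e_\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main3}]
Let $J$ be a nonzero proper closed ideal of $C^*(G)$, and let $\pi$ be a unitary representation of $G$ whose kernel in $C^*(G)$ is $J$. Since $G$ is amenable, the regular representation is faithful on $C^*(G)$, so $\pi$ does not weakly contain it. By Theorem \ref{thm:main2}, $\pi$ is a multiple of the trivial representation. Thus $J$ is the augmentation ideal.

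Now let $J$ be a nonzero proper ideal of $\F[G]$. It suffices to show that $J$ contains the augmentation ideal, which has codimension one. Extending scalars, we may assume that $\F$ is algebraically closed. Choose $p\in\{2,3\}$ different from the characteristic of $\F$, and a primitive $p$-th root of unity $\zeta\in\F$. We use the gates $a_{k,u}$ of order $p$.

We first find a nonzero element of $J\cap\F[L]$. Take $x\in J$ with $e\in\supp x$. For each $g\in\supp x\sm\{e\}$ choose a point $u_g$ as in Lemma \ref{lem:key}. There are infinitely many choices, so we can arrange that all the points $u_g$ and $gu_g$ are distinct. Let $U$ be the set of these points. For large $k$, the gates $a_{k,u}$ with $u\in U$ generate a group $M\cong(\Z/p\Z)^U$. Define $\chi$ by
$$\chi(a_{k,u_g})=1,\qquad \chi(a_{k,gu_g})=\zeta .$$
By Lemmas \ref{lem:key} and \ref{lem:idem}, $e_\chi\in J\cap\F[L]$.

So we may assume that $x\in\F[L]$. Since $J$ is proper, $\supp x\ne\{e\}$. Choose the points $u_g$ and the set $U$ for this new $x$ as before, and take $k$ with $\supp x\subset L_k$ and $U\subset X_k$. Let $Y\subset X_{k+1}$ be the set of configurations which take the value $0$ nowhere. For $u\in X_k$, let $a_u'$ agree with $a_{k,u}$ on $Y$ and fix $X_{k+1}\sm Y$ pointwise. This permutation is even because $\alpha$ is, so $a'_u\in L_{k+1}$. Moreover $ga_u'g^{-1}=a'_{gu}$ for $g\in L_k$.

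The elements $a'_u$ with $u\in U$ generate a group $M'\cong(\Z/p\Z)^U$. As before, Lemma \ref{lem:idem} gives $e_{\chi'}\in J$ for a nontrivial homomorphism $\chi':M'\to\F^*$.

The group $M'$ acts freely on $Y$ and trivially on $X_{k+1}\sm Y$. So every automorphism of $M'$ is induced by conjugation by a permutation of $Y$. After multiplying by a transposition of two points outside $Y$ if necessary, we may take this permutation in $L_{k+1}$. The automorphisms of $M'$ permute the nontrivial homomorphisms $M'\to\F^*$ transitively. Hence $J$ contains the idempotents of all of them, and so it contains $a-1$ for every $a\in M'$.

The set $\{g\in G:~g-1\in J\}$ is therefore a nontrivial normal subgroup of $G$. Since $G$ is simple, $J$ contains the augmentation ideal.
\end{proof}

\begin{remark}
We do not know whether a finitely presented amenable group can have the properties in Theorem \ref{thm:main1}, or whether every countable amenable group embeds in a finitely generated amenable group that has them.
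\end{remark}

\end{document}
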